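\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage,hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lthm}{Theorem}
\renewcommand{\thelthm}{\Alph{lthm}}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cW}{\mathcal{W}}
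\newcommand{\fl}{\mathfrak{l}}
\newcommand{\vp}{\varphi}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Fil}{\operatorname{Fil}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Sel}{\operatorname{Sel}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Reg}{\operatorname{Reg}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Dcris}{\DD_{\mathrm{cris}}}
\newcommand{\Acris}{A_{\mathrm{cris}}}
\newcommand{\Ainf}{A_{\mathrm{inf}}}
\newcommand{\Bcris}{B_{\mathrm{cris}}}
\newcommand{\BdR}{B_{\mathrm{dR}}}
\newcommand{\Jord}{J_{\mathrm{ord}}}
\newcommand{\Jcrit}{J_{\mathrm{crit}}}

\begin{document}

\title[Non-vanishing of $\cL$-invariants]{Non-vanishing of $\cL$-invariants for non-ordinary refinements of symmetric powers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be a non-CM elliptic curve over a totally real field. We compute the Greenberg--Benois $\cL$-invariants of each even symmetric power of $A$ modulo $p$, at all but finitely many of the ordinary primes where $A[p]$ is locally non-split and the traces of Frobenius are not $\pm1$ modulo $p$. The answer is a product of harmonic sums, and it is non-zero unless the refinement is the ordinary one at some place above $p$. For every $m$ and every large $p$, we also produce infinitely many non-CM newforms of level prime to $p$ for which all the non-ordinary $\cL$-invariants of the $2m$-th symmetric power are non-zero. The proofs use no transcendence theory. They rest on an integrality theorem for semistable extensions of Fontaine--Laffaille lattices of arbitrary rank.
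\end{abstract}

\subjclass[2020]{11R23 (primary); 11F80, 11F67, 11S25 (secondary)}
\keywords{Iwasawa theory, exceptional zeros, symmetric powers, non-ordinary refinements}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}
Let $p$ be an odd prime and let $E$ be a finite extension of $\Qp$, with ring of integers $\cO$, uniformizer $\varpi$ and residue field $\FF$. The cyclotomic character $\chi$ has Hodge--Tate weight $1$, and $\log_p p=0$. We write
\[
H_r=1+\frac12+\cdots+\frac1r,\qquad H_0=0 .
\]

Let $V$ be the $p$-adic realization of a critical motive of weight $-2$ over $\QQ$, and suppose that $V$ is crystalline at $p$. By a \emph{refinement} of $V$ we mean a regular submodule in the sense of Perrin-Riou, that is, a $\vp$-stable complement $D$ of $\Fil^0$ in $\Dcris(V)$. Each refinement determines an Iwasawa theoretic Selmer complex \cite{Pot,Ben14} and, conjecturally, a $p$-adic $L$-function \cite{PR95}. When
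\[
e=\dim D^{\vp=1/p}
\]
is positive, this function has an \emph{exceptional zero}. Extending Greenberg's work \cite{Gre} on the ordinary refinement, Benois \cite{Ben11,Ben14} defined an $e\times e$ determinant $\cL(V,D)$. He conjectured that the zero has order $e$, and that $\cL(V,D)$ is the factor relating the leading term to the complex $L$-value. In particular, one expects that
\begin{equation}\label{eq:conj}
\cL(V,D)\neq0 .
\end{equation}

Even symmetric powers of modular forms are the basic examples with an exceptional zero at a prime of good reduction. In their work on non-ordinary symmetric squares, B\"uy\"ukboduk, Lei and Venkat \cite{BLV} remove this zero by means of an auxiliary twist (their hypothesis $(\Psi_2)$). Here we keep the zero and study \eqref{eq:conj}. We treat all even symmetric powers, with no restriction on $e$. Our primes will be ordinary, and it is the refinement that will be non-ordinary.

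\subsection{Main results}
Fix an integer $m\ge1$. Let $\cJ_m$ be the set of $m$-element subsets of $\{\pm1,\ldots,\pm m\}$, and put
\[
\Jord=\{1,\ldots,m\},\qquad \Jcrit=\{-1,\ldots,-m\}.
\]
Let $F$ be a totally real field. Fix a character $\epsilon:G_F\to\{\pm1\}$ that sends every complex conjugation to $(-1)^{m+1}$; for odd $m$ one may take $\epsilon=1$. Given an elliptic curve $A/F$, we set
\[
V_A=\operatorname{Ind}_F^\QQ\left(\Sym^{2m}(V_pA)(1-m)\otimes\epsilon\right).
\]
The parity condition on $\epsilon$ says that $V_A$ is critical. We consider the following hypothesis on $p$.
\begin{itemize}
\item[\textbf{(NS)}] At each place $v\mid p$, the character $\epsilon$ is trivial on $G_{F_v}$, the curve $A$ has good ordinary reduction, and the $G_{F_v}$-module $A[p]$ is non-split.
\end{itemize}
If \textbf{(NS)} holds and $p$ is unramified in $F$, then $\Dcris(V_A)$ is the direct sum of $F_v$-lines $D_{v,j}$ of slope $-1-j$, where $v\mid p$ and $|j|\le m$. For a family $\mathbf J=(J_v)_{v\mid p}$ of elements of $\cJ_m$, let
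\[
D_{\mathbf J}=\bigoplus_{v\mid p}\ \bigoplus_{j\in J_v\cup\{0\}}D_{v,j}.
\]
This is a refinement, and its invariant $e$ is the number of places above $p$. The set $\Jord$ gives Greenberg's ordinary condition, and $\Jcrit$ corresponds to the $p$-stabilization of critical slope. When $F=\QQ$, every refinement with an exceptional zero is of the form $D_J$. We need one mild condition on $\mathbf J$, which is empty for $\Jcrit$.
\begin{itemize}
\item[\textbf{(NA)}] For each $v\mid p$, either $-1\in J_v$ or $a_v(A)^2\not\equiv1\pmod p$.
\end{itemize}

\begin{lthm}[Corollary~\ref{cor:A}]\label{thmA}
Suppose that $A$ has no complex multiplication over $\overline F$. There is a finite set of primes, depending only on $(F,A,m,\epsilon)$, such that for every $p$ outside this set satisfying \textup{\textbf{(NS)}} and every $\mathbf J$ satisfying \textup{\textbf{(NA)}},
\[
\cL(V_A,D_{\mathbf J})\equiv\prod_{v\mid p}\Big(\sum_{j\in J_v}\frac1j-H_m\Big)\pmod p .
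\]
Moreover, $\cL(V_A,D_{\mathbf J})$ is a $p$-adic unit, and in particular non-zero, unless $J_v=\Jord$ for some $v$.
\end{lthm}

For example, when $F=\QQ$ the critical slope $\cL$-invariant of $\Sym^{2m}A$ is congruent to $-2H_m$, so it depends on $m$. Benois' main theorem in \cite{Ben14} says that if $\cL(V,D)\ne0$, then Perrin-Riou's algebraic $p$-adic $L$-function of $(V,D)$ vanishes to order exactly $e$ at the trivial character. Theorem~\ref{thmA} therefore determines this order whenever no $J_v$ equals $\Jord$.

Our second result concerns newforms of any even weight $k\ge2$, and it keeps $p$ fixed. Take $F=\QQ$. For a newform $g$ of weight $k$ and trivial character, let $\rho_g$ be its Galois representation at a prime above $p$, normalized so that $\det\rho_g=\chi^{k-1}$. Put
\[
V_g=\Sym^{2m}\rho_g\otimes\chi^{1-m(k-1)}\epsilon .
\]
If $g$ is ordinary at this prime, the refinements $D_J$ are defined as before (see \S\ref{S:local}). We attach to $J\in\cJ_m$ the polynomials
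\begin{equation}\label{eq:QG}
Q_J(X)=\prod_{j\in J}\Big(1-\frac Xj\Big),\qquad G_J(X)=\sum_{j=0}^m\binom mjQ_J(j)(X-1)^j
\end{equation}
and the rational number
\begin{equation}\label{eq:H}
\cH_k(J)=\int_0^1\frac{1-G_J(\tau^{k-1})}{1-\tau}\,d\tau .
\end{equation}
Lemma~\ref{lem:harmonic} shows that $\cH_2(J)=H_m-\sum_{j\in J}1/j$, and that $\cH_k(\Jcrit)>0$ for all $k$ and $m$.

\begin{lthm}[Corollary~\ref{cor:B}]\label{thmB}
Let $p>\max\{2m(k-1)+1,\,2m+3\}$ be a prime with $\epsilon(p)=1$. Let $\bar\rho:G_\QQ\to\mathrm{GL}_2(\FF_p)$ arise from an ordinary newform $f$ of weight $k$, trivial character and square-free level prime to $p$. Suppose that the image of $\bar\rho$ contains $\SL_2(\FF_p)$ and that $\bar\rho|_{G_{\Qp}}$ is non-split. Then $\bar\rho$ arises from infinitely many newforms $g$ of weight $k$, trivial character and square-free level prime to $p$ such that
\[
\cL(V_g,D_J)\equiv-\cH_k(J)\pmod p
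\]
for all $J\in\cJ_m$. \textup{(}If $k=2$ and $a_p(f)^2\equiv1$, we require $-1\in J$.\textup{)}
\end{lthm}

In weight two such representations $\bar\rho$ exist for every large $p$, which gives an unconditional statement.

\begin{corollary}[Corollary~\ref{cor:existence}]\label{cor:intro}
Let $m\ge1$ and let $p$ be sufficiently large in terms of $m$. Choose $\epsilon$ with $\epsilon(p)=1$. There are infinitely many non-CM newforms $g$ of weight two and level prime to $p$, ordinary at a prime above $p$, such that $\cL(V_g,D)\neq0$ for each of the $\binom{2m}{m}-1$ non-ordinary refinements $D$ that have an exceptional zero.
\end{corollary}

Both theorems come from a purely local statement. Let $V$ be a crystalline representation of $G_{\Qp}$ with $\Dcris(V)^{\vp=1}=0$. A class $c\in H^1_g(\Qp,V)$ has a valuation $\ord(c)\in\Dcris(V)^{\vp=1/p}$ and a logarithm $\log(c)\in\Dcris(V)/\Fil^0$ (see \S\ref{S:ordlog}). For $V=\Qp(1)$ these are $\ord_p$ and $\log_p$. The two coordinates are independent over $E$, but on a lattice they satisfy a congruence.

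\begin{lthm}[Theorem~\ref{thm:local}]\label{thmC}
Suppose that the Hodge--Tate weights of $V$ lie in an interval of length at most $p-2$ containing $0$ and $1$. Let $T\subset V$ be a stable lattice, and let $M=\bigoplus M_j$ be its Fontaine--Laffaille module, split according to Hodge--Tate weights. For every $\nu=\sum\nu_j\in M^{\vp=1/p}$ there is a class $c\in H^1(\Qp,T)$, semistable after inverting $p$, with
\[
\ord(c)=\nu,\qquad \log(c)=-\sum_{j\ge2}H_{j-1}\,\nu_j .
\]
\end{lthm}

When a suitable Selmer group vanishes, every such class agrees with a global class up to an \emph{integral} crystalline one. The $\cL$-invariant is then an explicit local term plus an error that lies in a known lattice. Under \textbf{(NS)} the error is divisible by $p$.

\begin{remark}\label{rem:limits}
We point out three limitations. For Greenberg's ordinary refinement our congruence reads $\cL\equiv0$, so \eqref{eq:conj} remains open in that case. By Serre--Tate theory, $A[p]$ splits at an ordinary unramified place exactly when $A$ is a canonical lift modulo $p^2$. This should happen for a very sparse set of primes, but it is a condition of Wieferich type, and we cannot show that a given curve satisfies \textbf{(NS)} infinitely often. Corollary~\ref{cor:intro} is not affected by this. Finally, we do not construct analytic $p$-adic $L$-functions for the refinements $D_{\mathbf J}$.
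\end{remark}

\subsection{Review of earlier related work}
The known cases of \eqref{eq:conj} mostly come from logarithms of algebraic numbers or from transcendence theory. They include Dirichlet characters, symmetric powers of CM forms with the ordinary refinement \cite{Har}, and symmetric powers of Tate curves over $\QQ$, where one uses \cite{BDGP}. Harron and Lei \cite{HL} expressed the exceptional zeros of symmetric powers of non-ordinary CM forms in terms of Benois' invariants.

For non-CM forms, the symmetric square at a good prime was studied by Perrin-Riou \cite{PR98}. Hida \cite{Hid} and Harron--Jorza \cite{HJ} expressed $\cL$-invariants of symmetric powers through derivatives of Hecke eigenvalues in $p$-adic families. For the ordinary symmetric square this gives non-vanishing at all but finitely many members of a Hida family with non-constant $U_p$-eigenvalue, without identifying the exceptions. Formulae relating $\cL$-invariants to derivatives of analytic $p$-adic $L$-functions are proved in \cite{Das,Ros,BGW}. We do not know of a previous proof of \eqref{eq:conj} for a symmetric power beyond the square of a non-CM form at a prime of good reduction.

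Harmonic sums appear in the work of Breuil and M\'ezard \cite{BM} on reductions of two-dimensional semistable representations, and more recently in \cite{CGY}. The truncated logarithm in the proof of Theorem~\ref{thmC} is modelled on the strongly divisible lattices of \cite{BM}. The same sums occur in the classical expansion of the polylogarithm at $1$, in which $\mathrm{Li}_j(e^z)$ contains the term $(H_{j-1}-\log(-z))z^{j-1}/(j-1)!$.

The two ways of making Selmer groups vanish in Section~\ref{S:selmer} are known techniques. The deduction from $R=\mathbb T$ theorems for almost all $p$ goes back to Mazur and Weston (see \cite{Wes}), and we use the theorem of Liu, Tian, Xiao, Zhang and Zhu \cite{LTXZZ}. The use of auxiliary Steinberg primes is due to Ramakrishna \cite{Ram}.

\section{Semistable extensions of Fontaine--Laffaille lattices}
The purpose of this section is to prove Theorem~\ref{thmC}. Here $V$ is an $E$-linear crystalline representation of $G_{\Qp}$. We put $\DD=\Dcris(V)$ and $t_V=\DD/\Fil^0\DD$, and we assume that $\DD^{\vp=1}=0$. Tensor products with period rings are taken over $\Zp$.

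\subsection{Set-up}
Let $\tilde p$ be a compatible system of $p$-power roots of $p$. The element $\xi=[\tilde p]-p$ generates the kernel of $\theta:\Ainf\to\cO_{\mathbb C_p}$. Put
\[
\fl=\log([\tilde p]/p)\in\Fil^1\BdR .
\]
For $\gamma\in G_{\Qp}$ we have $\gamma(\fl)=\fl+\kappa(\gamma)t$, where $t$ is the usual period of $\Zp(1)$ and $\kappa:G_{\Qp}\to\Zp$ is the Kummer cocycle of $p$. Recall that $\fl\notin\operatorname{Frac}\Bcris$. Since $[\tilde p]=\xi+p$ and $\xi^p\in p\Acris$, we have
\begin{equation}\label{eq:xi}
[\tilde p]^p\equiv\xi^p\pmod{p^2\Ainf},\qquad [\tilde p]^p\in p\Acris,\qquad \vp(\xi)\in p\Acris .
\end{equation}
We identify $\BdR\otimes V$ with $\BdR\otimes\DD$, and abbreviate $\BdR^+\otimes V=\Fil^0(\BdR\otimes\DD)$ to $\Fil^0$. The fundamental exact sequence \cite[\S1]{BK} then reads
\begin{equation}\label{eq:fund}
0\longrightarrow V\longrightarrow(\Bcris\otimes\DD)^{\vp=1}\longrightarrow(\BdR\otimes\DD)/\Fil^0\longrightarrow0 .
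\end{equation}

For integral statements we impose the following condition.
\begin{itemize}
\item[\textbf{(FL)}] The Hodge--Tate weights of $V$ lie in $[w_0,w_1]$, where $w_0\le0<w_1$ and $w_1-w_0\le p-2$.
\end{itemize}
For a stable lattice $T\subset V$, let $H^1_f(\Qp,T)$ be the preimage of $H^1_f(\Qp,V)$.

\begin{proposition}[Fontaine--Laffaille, Bloch--Kato]\label{prop:FL}
Assume \textup{\textbf{(FL)}}. To each stable $\cO$-lattice $T\subset V$ there corresponds an $\cO$-lattice $M\subset\DD$ with the following properties.
\begin{itemize}
\item[i)] Choose a splitting $M=\bigoplus_jM_j$ with $M\cap\Fil^{-i}\DD=\bigoplus_{j\le i}M_j$ for all $i$. Then $\vp^{-1}(M)=\bigoplus_jp^jM_j$.
\item[ii)] Put $\cA=t^{w_0}\Acris\otimes M$ and $\Fil^0\cA=\cA\cap\Fil^0$. Then $\vp(\Fil^0\cA)\subset\cA$, and the sequence
\[
0\longrightarrow T\longrightarrow\Fil^0\cA\xrightarrow{\,1-\vp\,}\cA\longrightarrow0
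\]
is exact.
\item[iii)] We have $H^1_f(\Qp,T)\cong M/(1-\vp)\Fil^0M$. After inverting $p$, the exponential map $t_V\to H^1_f(\Qp,V)$ is induced by $1-\vp$, up to sign.
\end{itemize}
\end{proposition}
\begin{proof}
See \cite{FL} and \cite[\S4, in particular Lemma~4.5]{BK}. For (ii), twist by $\chi^{-w_0}$ and see also \cite{Niz}.
\end{proof}

We say that $M_j$ has \emph{weight} $j$. Note that $\Acris\otimes M\subset\cA$, because $w_0\le0$. We shall also use that the Fontaine--Laffaille functor is exact and fully faithful on lattices and on torsion modules, and that it respects twists, unramified induction and tensor products as long as the weights stay in an interval of length $p-2$.

\subsection{The valuation and the logarithm}\label{S:ordlog}
Let $\nu\in\DD^{\vp=1/p}$ and $\delta\in t_V$. By \eqref{eq:fund} there is an element $b\in(\Bcris\otimes\DD)^{\vp=1}$, unique modulo $V$, such that
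\begin{equation}\label{eq:b}
b\equiv\delta-\fl\nu\pmod{\Fil^0}.
\end{equation}
Consider the cocycle
\begin{equation}\label{eq:cocycle}
\gamma\longmapsto(\gamma-1)(b+\fl\nu)=(\gamma-1)b+\kappa(\gamma)\,t\nu .
\end{equation}
Its values lie in $\Fil^0$ by \eqref{eq:b}. They are fixed by $\vp$, since $\vp(t\nu)=t\nu$. Hence they lie in $V$. We write $c(\nu,\delta)$ for the resulting class, which belongs to $H^1_g(\Qp,V)$ by construction. We have $c(0,\delta)=\exp(\delta)$.

\begin{lemma}\label{lem:coordinates}
The map $c:\DD^{\vp=1/p}\oplus t_V\to H^1_g(\Qp,V)$ is an isomorphism, and it identifies $t_V$ with $H^1_f(\Qp,V)$.
\end{lemma}
\begin{proof}
If \eqref{eq:cocycle} is the coboundary of $v\in V$, then $b+\fl\nu-v$ is Galois invariant, so it lies in $\DD$. Thus $\fl\nu\in\Bcris\otimes\DD$, which forces $\nu=0$. Since $\DD^{\vp=1}=0$, the exponential is an isomorphism $t_V\cong H^1_f(\Qp,V)$, and so $\delta=0$ as well. Surjectivity follows because $H^1_g/H^1_f$ has the same dimension as $\DD^{\vp=1/p}$, by \cite[Corollary~3.8.4]{BK}.
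\end{proof}

\begin{defn}
For $z=c(\nu,\delta)$ we put $\ord(z)=\nu$ and $\log(z)=\delta$. We use the same notation for a class in $H^1(\Qp,T)$ whose image in $H^1(\Qp,V)$ is $z$.
\end{defn}

\begin{remark}\label{rem:filtered}
Let $V'$ be the extension of $E$ by $V$ given by \eqref{eq:cocycle}, and let $v'\in V'$ be the corresponding lift of $1$. Then $d=v'-b-\fl\nu$ lies in $\DD_{\mathrm{st}}(V')$, and
\[
\vp(d)=d,\qquad Nd=\nu,\qquad d+\delta\in\Fil^0 ,
\]
with the convention $N\fl=-1$. So $\ord$ and $\log$ can be read off from the filtered $(\vp,N)$-module of $V'$. By Berger's equivalence \cite{Ber}, they extend functorially to crystalline $(\vp,\Gamma)$-modules without the Frobenius eigenvalue $1$. For $V=\Qp(1)$ they are the maps $\ord_p$ and $\log_p$ of Kummer theory.
\end{remark}

\subsection{Integrality}
We now assume \textbf{(FL)}, and fix $T$ and $M=\bigoplus M_j$ as in Proposition~\ref{prop:FL}.

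\begin{defn}\label{def:h}
Let $h:\DD\to t_V$ be the linear map $\sum_j\nu_j\mapsto\sum_{j\ge2}H_{j-1}\nu_j$, where $\nu_j\in M_j[1/p]$. Let $\LL(T)$ be the image of $(1-\vp)^{-1}M$ in $t_V$.
\end{defn}

By Proposition~\ref{prop:FL}(iii), we have
\begin{equation}\label{eq:LL}
\log H^1_f(\Qp,T)=\LL(T).
\end{equation}

\begin{theorem}\label{thm:local}
For every $\nu\in M^{\vp=1/p}$, the class $c(\nu,-h(\nu))$ lies in the image of $H^1(\Qp,T)$.
\end{theorem}
\begin{proof}
We construct an element $b$ as in \eqref{eq:b} for which the cocycle \eqref{eq:cocycle} takes values in $T$.

Since $p\nu=\vp^{-1}(\nu)$, Proposition~\ref{prop:FL}(i) gives
\begin{equation}\label{eq:nu}
\nu_j\in p^{j-1}M_j,\qquad\text{and therefore}\qquad\vp(\nu_j)\in p^{-1}M .
\end{equation}
For $2\le j\le w_1$, consider the polynomial
\[
P_j(X)=\sum_{i=1}^{j-1}\frac{(1-X)^i-1}{i}\in X\,\Zp[X],
\]
which has degree $j-1$. Put $z=[\tilde p]/p$ and
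\[
b_0=\sum_{j\ge2}P_j(z)\,\nu_j .
\]
We have $-\fl=\sum_{i\ge1}(1-z)^i/i$, and $(1-z)^i\nu_j\in\Fil^0$ whenever $i\ge j$. It follows that
\begin{equation}\label{eq:b0}
b_0\equiv-h(\nu)-\fl\nu\pmod{\Fil^0}.
\end{equation}
The first half of \eqref{eq:nu} shows that $b_0\in\Ainf\otimes M$. As $P_j$ has no constant term and $\vp(z)=[\tilde p]^p/p\in\Acris$, the second half shows that
\[
\vp(b_0)=p^{-2}[\tilde p]^p\,a\qquad\text{for some }a\in\Acris\otimes M .
\]

Let $\cI=p^{-2}\xi^p\Acris\otimes M$. This module is Galois stable, and it is contained in $\Fil^0$ because $w_1\le p$. By \eqref{eq:xi} and the inclusion $\vp(M)\subset p^{-w_1}M$, we have
\begin{equation}\label{eq:I}
\vp(\cI)\subset p^{p-2-w_1}\Acris\otimes M\subset\cA .
\end{equation}
Set $b_1=p^{-2}\xi^pa\in\cI$. Then $\vp(b_0)-b_1\in\cA$ by \eqref{eq:xi}, so that
\[
(1-\vp)(b_0+b_1)=b_0-(\vp(b_0)-b_1)-\vp(b_1)\in\cA .
\]
Proposition~\ref{prop:FL}(ii) provides $b_2\in\Fil^0\cA$ such that $b=b_0+b_1+b_2$ is fixed by $\vp$. Both $b_1$ and $b_2$ lie in $\Fil^0$. By \eqref{eq:b0}, the element $b$ therefore satisfies \eqref{eq:b} with $\delta=-h(\nu)$.

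Let $v\in V$ be the value of \eqref{eq:cocycle} at $\gamma$, and write $v=v_0+v_1$ with
\[
v_0=(\gamma-1)(b_0+b_2)+\kappa(\gamma)t\nu\in\cA,\qquad v_1=(\gamma-1)b_1\in\cI .
\]
Since $v$ and $v_1$ lie in $\Fil^0$, we have $v_0\in\Fil^0\cA$, and hence $\vp(v_0)\in\cA$. Together with \eqref{eq:I}, this gives $v=\vp(v)\in\cA$. Thus $v\in(\Fil^0\cA)^{\vp=1}=T$.
\end{proof}

\section{Selmer groups and $\cL$-invariants}
In this section we turn Theorem~\ref{thm:local} into a congruence for global classes. It holds for representations of any dimension and with any Newton polygon.

\subsection{Global classes with prescribed valuation}
Let $T$ be a free $\cO$-module of finite rank with a continuous action of $G_\QQ$, unramified almost everywhere, and let $V=T[1/p]$. The symbols $\DD$, $t_V$, $M$, $h$ and $\LL(T)$ refer to its restriction to $G_{\Qp}$. Let $T^\vee$ be the Pontryagin dual of $T$. The Bloch--Kato Selmer group $\Sel(T^\vee(1))$ is cut out by the annihilators of the groups $H^1_f(\QQ_\ell,T)$. We assume the following.
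\begin{itemize}
\item[\textbf{(Loc)}] $V$ is crystalline at $p$ and satisfies \textbf{(FL)}. Moreover, $\DD^{\vp=1}=0$ and $\vp$ is semisimple at the eigenvalue $1/p$.
\item[\textbf{(Crit)}] $H^0(\QQ,V^*(1))=0$ and $\dim t_V=\dim H^0(\mathbb R,V)$.
\item[\textbf{(Sel)}] $\Sel(T^\vee(1))=0$.
\end{itemize}
Let $H^1_g(\QQ,V)$ be the space of classes that lie in $H^1_g$ at $p$ and in $H^1_f$ at all other primes.

\begin{proposition}\label{prop:global}
The map $\ord\circ\res_p:H^1_g(\QQ,V)\to\DD^{\vp=1/p}$ is an isomorphism. Let $z_\nu$ be the preimage of $\nu$, and put $\Reg(\nu)=\log(\res_pz_\nu)$. Then
\[
\Reg(\nu)\equiv-h(\nu)\pmod{\LL(T)}\qquad\text{for all }\nu\in M^{\vp=1/p}.
\]
\end{proposition}
\begin{proof}
Hypothesis \textbf{(Sel)} implies that $H^1_f(\QQ,V^*(1))=0$, and \textbf{(Loc)} implies that $H^0(\QQ,V)=0$. By \textbf{(Crit)} and the Euler characteristic formula \cite[II.2.2.2]{FPR},
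\[
\dim H^1_f(\QQ,V)=\dim H^1_f(\QQ,V^*(1))+\dim t_V-\dim H^0(\mathbb R,V)=0 .
\]
Hence $\ord\circ\res_p$ is injective.

Let $H^1_{f,\{p\}}(\QQ,T)$ be the Selmer group of $T$ with no condition at $p$. By Poitou--Tate duality \cite[Theorem~1.7.3]{Rub}, the cokernel of
\[
H^1_{f,\{p\}}(\QQ,T)\longrightarrow H^1(\Qp,T)/H^1_f(\Qp,T)
\]
embeds in the dual of $\Sel(T^\vee(1))$, so this map is surjective. Let $\nu\in M^{\vp=1/p}$, and let $c\in H^1(\Qp,T)$ lift $c(\nu,-h(\nu))$, as in Theorem~\ref{thm:local}. We obtain $z\in H^1_{f,\{p\}}(\QQ,T)$ with $\res_pz-c\in H^1_f(\Qp,T)$. The image of $z$ lies in $H^1_g(\QQ,V)$ and has valuation $\nu$, which proves surjectivity. The congruence follows from \eqref{eq:LL}.
\end{proof}

\subsection{The $\cL$-invariant}
Let $D\subset\DD$ be a refinement. By \textbf{(Loc)} we have $D=D^{\vp=1/p}\oplus(1-p\vp)D$. We write
\[
\pi_D:t_V\cong D\longrightarrow D^{\vp=1/p}
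\]
for the projection onto the first summand.

\begin{defn}\label{def:L}
We set $\cL(V,D)=\det\left(\pi_D\circ\Reg\mid D^{\vp=1/p}\right)$.
\end{defn}

\begin{remark}
Up to a sign convention, this is the invariant of \cite[\S3.1]{Ben14}. Indeed, let $\mathbf F_0\supset\mathbf F_{-1}$ be the $(\vp,\Gamma)$-submodules of $\DD^\dagger_{\mathrm{rig}}(V)$ attached to $D\supset(1-p\vp)D$. Their quotient $\mathbf W$ is a direct sum of modules $t^r\mathcal R(\chi)$ with $r\ge0$, where $\mathcal R$ is the Robba ring. Benois takes the global classes whose restriction at $p$ comes from $H^1(\mathbf F_0)$, projects them to $H^1(\mathbf W)$, and forms the determinant of the ratio of their two coordinates. These global classes are the $z_\nu$ with $\nu\in D^{\vp=1/p}$. The two coordinates on $H^1(t^r\mathcal R(\chi))\cong H^1(\Qp,E(1))$ are $\log_p$ and $\ord_p$ (see \cite[\S1.5]{Ben11}). The functoriality in Remark~\ref{rem:filtered} now gives Definition~\ref{def:L}.
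\end{remark}

\section{Symmetric powers}
We now evaluate $\pi_D$ on the main term and on the error term of Proposition~\ref{prop:global}, when $V$ is an even symmetric power of an ordinary representation of dimension two. Throughout this section we put $n=k-1$ and assume that $2mn\le p-2$.

\subsection{Local theory}\label{S:local}
Let $K/\Qp$ be a finite unramified extension with Frobenius $\sigma$. We assume that $K=\Qp$ or $\cO=\Zp$, so that $\cW=\cO_K\otimes\cO$ is a discrete valuation ring. Its fraction field is denoted by $\cK$. Let $R$ be a crystalline representation of $G_K$ over $\cO$ that fits into an exact sequence
\[
0\longrightarrow\cO(\chi^n\psi^{-1})\longrightarrow R\longrightarrow\cO(\psi)\longrightarrow0,
\]
where $\psi$ is unramified and $\psi^2\ne1$. We assume that \emph{this sequence is non-split modulo $\varpi$}.

The Fontaine--Laffaille module $M_R$ has a $\cW$-basis $x,\omega$, where $x$ spans the submodule of weight $n$ and $\omega$ spans $\Fil^0M_R$. Since $\det R=\cO(n)$, we may scale $x$ so that
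\[
\vp(x)=p^{-n}u^{-1}x,\qquad\vp(\omega)=u\,\omega+s\,x
\]
with $u\in\cW^\times$ and $s\in\cW$. The norm $N_{K/\Qp}(u)$ is the value of $\psi^{\pm1}$ on Frobenius.

\begin{lemma}\label{lem:lambda}
There is an element $\lambda\in p^n\cW^\times$ such that $y=\omega+\lambda x$ satisfies $\vp(y)=uy$.
\end{lemma}
\begin{proof}
If $s$ were not a unit, then $\omega$ would span a subobject of $M_R/\varpi M_R$ complementary to the one spanned by $x$, and $R/\varpi R$ would split. Thus $s\in\cW^\times$. The condition on $y$ is the equation $\sigma(\lambda)=p^nu(u\lambda-s)$. Successive approximation gives a solution in $\cW$. The equation shows first that $\lambda\in p^n\cW$, and then that $p^{-n}\lambda$ is a unit.
\end{proof}

Put $T=(\Sym^{2m}R)(1-mn)$ and $V=T[1/p]$. We apply the notation of Section~2 to their inductions to $G_{\Qp}$. The module $M$ consists of the forms of degree $2m$ in $x,\omega$ over $\cW$, with Frobenius $p^{mn-1}\Sym^{2m}\vp$. We split it by the monomials $x^{m+i}\omega^{m-i}$, which have weight $1+in$. In particular, $\Fil^0\DD$ consists of the multiples of $\omega^{m+1}$. The elements
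\[
v_j=x^{m+j}y^{m-j}\qquad(|j|\le m)
\]
form another $\cW$-basis of $M$, and
\begin{equation}\label{eq:phiv}
\vp(v_j)=p^{-1-jn}u^{-2j}v_j .
\end{equation}
The slope $0$ occurs only if $n=1$ and $j=-1$. As $\psi^2\neq1$, we have $\DD^{\vp=1}=0$. On $\cK v_0$ the operator $p\vp$ acts as $\sigma$. Hence $\vp$ is semisimple at $1/p$, and $M^{\vp=1/p}=\cO v_0$.

For $J\in\cJ_m$, we put $D_J=\bigoplus_{j\in J\cup\{0\}}\cK v_j$.

\begin{lemma}\label{lem:projection}
The submodule $D_J$ is a complement of $\Fil^0\DD$. Let $\pi_J:t_V\cong D_J\to\cK v_0$ be the projection along the lines $\cK v_j$ with $j\in J$. Then
\[
\pi_J(v_j)=Q_J(j)\,\lambda^{-j}v_0\qquad(|j|\le m).
\]
\end{lemma}
\begin{proof}
For a polynomial $Q\in\cK[X]$ of degree at most $m$, let $\phi_Q$ be the $\cK$-linear form on $\DD$ with $\phi_Q(\lambda^jv_j)=Q(j)$. Since $\omega=y-\lambda x$, the space $\Fil^0\DD$ is spanned by the elements
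\[
\lambda^ix^{m+i}y^{-1-i}\omega^{m+1}=\sum_{r=0}^{m+1}(-1)^r\binom{m+1}r\lambda^{i+r}v_{i+r}\qquad(-m\le i\le-1).
\]
The form $\phi_Q$ sends such an element to an $(m+1)$-st finite difference of $Q$, which is zero. Comparing dimensions, we see that the $\phi_Q$ are all the $\cK$-linear forms on $t_V$. A non-zero $Q$ cannot vanish on the $m+1$ points of $J\cup\{0\}$, so $D_J\to t_V$ is an isomorphism. Finally, $Q_J$ vanishes on $J$ and $Q_J(0)=1$, so $\pi_J=\phi_{Q_J}(\,\cdot\,)\,v_0$.
\end{proof}

\begin{proposition}\label{prop:symlocal}
Let $J\in\cJ_m$.
\begin{itemize}
\item[i)] We have $\pi_J(h(v_0))=\cH_k(J)\,v_0$, and $\cH_k(J)\in\ZZ_{(p)}$.
\item[ii)] Suppose that $n>1$, or that $-1\in J$, or that $\psi^2\not\equiv1\pmod\varpi$. Then $\pi_J(\LL(T))\subset p\,\cW v_0$.
\end{itemize}
\end{proposition}
\begin{proof}
For $0\le i\le m$, the component of weight $1+in$ of $v_0=x^m(\omega+\lambda x)^m$ is
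\[
v_{0,i}=\binom mi\lambda^ix^{m+i}\omega^{m-i}.
\]
For an indeterminate $X$, we have
\[
\sum_{i=0}^mX^iv_{0,i}=x^m\big(y+(X-1)\lambda x\big)^m=\sum_{j=0}^m\binom mj(X-1)^j\lambda^jv_j .
\]
By Lemma~\ref{lem:projection}, the image of this expression under $\pi_J$ is $G_J(X)v_0$. Write $G_J(X)=\sum_i g_iX^i$; the coefficients lie in $\ZZ_{(p)}$ because $p>m$. Then $\pi_J(v_{0,i})=g_iv_0$, and so $\pi_J(h(v_0))=\sum_ig_iH_{in}v_0$. Each $H_{in}$ is $p$-integral, since $mn<p$. Part (i) follows from the identities $G_J(1)=1$ and $H_r=\int_0^1(1-\tau^r)(1-\tau)^{-1}d\tau$.

For (ii), note that $(1-\vp)^{-1}M$ is the direct sum of the modules $(1-\vp)^{-1}\cW v_j$, and that
\[
\pi_J(v_j)\in p^{-jn}\cW v_0
\]
by Lemmas~\ref{lem:lambda} and \ref{lem:projection}. If $j\ge0$, then \eqref{eq:phiv} gives $(1-\vp)^{-1}\cW v_j=p^{1+jn}\cW v_j$, whose image lies in $p\,\cW v_0$. If $j<0$ and $(n,j)\ne(1,-1)$, then $\vp$ is topologically nilpotent on $\cW v_j$. So $(1-\vp)^{-1}\cW v_j=\cW v_j$, and the image again lies in $p\,\cW v_0$.

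It remains to treat $(n,j)=(1,-1)$. If $-1\in J$, then $\pi_J$ kills $\cK v_{-1}$. Otherwise $\vp^{[K:\Qp]}$ acts on $\cW v_{-1}$ as the scalar $N_{K/\Qp}(u)^2$, which is not $1$ modulo $\varpi$. Then $1-\vp$ is bijective on $\cW v_{-1}$, and we conclude as before.
\end{proof}

\subsection{The harmonic sums}
We next check that the main term does not vanish.

\begin{lemma}\label{lem:harmonic}
Let $J\in\cJ_m$.
\begin{itemize}
\item[i)] We have $\cH_2(J)=H_m-\sum_{j\in J}1/j$. This number is positive unless $J=\Jord$.
\item[ii)] We have $\cH_k(\Jcrit)>0$ for every $k\ge2$.
\end{itemize}
\end{lemma}
\begin{proof}
Write $Q_J(X)=1+XQ_1(X)$, so that $\deg Q_1<m$ and $Q_1(0)=-\sum_{j\in J}1/j$. Integrating \eqref{eq:H} term by term gives
\[
\cH_2(J)=\sum_{j=1}^m(-1)^{j-1}\binom mj\frac1j+\sum_{j=1}^m(-1)^{j-1}\binom mjQ_1(j).
\]
The first sum is $H_m$. The second is $Q_1(0)$, because the $m$-th finite difference of $Q_1$ vanishes. Among the $m$-element subsets of $\{\pm1,\ldots,\pm m\}$, the sum of reciprocals attains its maximum $H_m$ only at $\Jord$. This proves (i).

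For $J=\Jcrit$ and $j\geq 0$ we have $Q_J(j)=\binom{m+j}{j}$. Hence
\[
G_J(X)=\sum_{j=0}^m\binom mj\binom{m+j}j(X-1)^j=\mathrm P_m(2X-1),
\]
where $\mathrm P_m$ is the Legendre polynomial. As $\mathrm P_m$ is non-constant and at most $1$ on $[-1,1]$, the integrand in \eqref{eq:H} is non-negative and not identically zero.
\end{proof}

For the symmetric square one finds $\cH_k(\Jcrit)=2H_{k-1}$.

\subsection{The congruence for $\cL$-invariants}
Let $F$ be a totally real field in which $p$ is unramified, with $[F:\QQ]<p$. We assume that $F=\QQ$ or $\cO=\Zp$, and that $k$ is even. Let $R$ be a representation of $G_F$ of rank two over $\cO$, unramified almost everywhere, with determinant $\chi^n$. Suppose that $R|_{G_{F_v}}$ is as in \S\ref{S:local} for every $v\mid p$, with unramified quotient $\psi_v$. Let $\epsilon$ be as in the introduction, and trivial on $G_{F_v}$ for all $v\mid p$. We put
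\begin{equation}\label{eq:W}
W=(\Sym^{2m}R)(-mn)\otimes\epsilon,\qquad T=\operatorname{Ind}_F^\QQ W(1),\qquad V=T[1/p].
\end{equation}
The lattice $W$ is self-dual, since $p>2m$. Shapiro's lemma therefore identifies $\Sel(T^\vee(1))$ with the Bloch--Kato Selmer group $\Sel(F,W\otimes E/\cO)$.

\begin{theorem}\label{thm:congruence}
Suppose that $H^0(F,W)=0$ and $\Sel(F,W\otimes E/\cO)=0$. Let $\mathbf J=(J_v)_{v\mid p}$. If $k=2$, assume that $-1\in J_v$ whenever $\psi_v^2\equiv1\pmod\varpi$. Then $D_{\mathbf J}=\bigoplus_vD_{J_v}$ is a refinement of $V$ with $e=\#\{v\mid p\}$, and
\[
\cL(V,D_{\mathbf J})\equiv\prod_{v\mid p}\big(-\cH_k(J_v)\big)\pmod{p\,\cO}.
\]
\end{theorem}
\begin{proof}
The Hodge--Tate weights of $V$ lie in $[1-mn,1+mn]$, and the rest of \textbf{(Loc)} was checked after \eqref{eq:phiv}. A complex conjugation acts on $W(1)$ with the eigenvalues $(-1)^{m+j}$ for $|j|\le m$. Exactly $m+1$ of these equal $1$, so
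\[
\dim H^0(\mathbb R,V)=(m+1)[F:\QQ]=\dim t_V .
\]
Thus \textbf{(Crit)} holds, and \textbf{(Sel)} holds by assumption. Lemma~\ref{lem:projection} shows that $D=D_{\mathbf J}$ is a refinement.

Let $\nu^{(v)}$ be the vector $v_0$ of \S\ref{S:local} at the place $v$. These vectors form a basis of $M^{\vp=1/p}$ over $\cO$ and of $D^{\vp=1/p}$ over $E$. On the summand of $t_V$ indexed by $v$, the map $\pi_D$ is the composite of $\pi_{J_v}$ with
\[
a\,\nu^{(v)}\longmapsto[F_v:\Qp]^{-1}\operatorname{Tr}_{F_v/\Qp}(a)\,\nu^{(v)} .
\]
The degree $[F_v:\Qp]$ is prime to $p$. By Propositions~\ref{prop:global} and \ref{prop:symlocal}, the matrix of $\pi_D\circ\Reg$ in this basis has entries in $\cO$, and it is congruent modulo $p$ to the diagonal matrix with entries $-\cH_k(J_v)$. We conclude by taking determinants.
\end{proof}

\section{Vanishing of Selmer groups}\label{S:selmer}
It remains to verify the Selmer hypothesis of Theorem~\ref{thm:congruence} in the settings of Theorems~\ref{thmA} and \ref{thmB}. We write $\overline W=W/\varpi W$. By \cite[Lemmas~1.3.8 and 1.5.4]{Rub}, the group $\Sel(F,W\otimes E/\cO)$ vanishes as soon as the following condition holds.
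\begin{itemize}
\item[$(\ast)$] A class in $H^1(F,\overline W)$ that lies in the image of $H^1_f(F_v,W)$ at every finite place $v$ is zero.
\end{itemize}

\subsection{Elliptic curves over totally real fields}
Let $A$, $F$, $m$ and $\epsilon$ be as in Theorem~\ref{thmA}. Define $W$ by \eqref{eq:W} with $R=T_pA$ and $n=1$.

\begin{proposition}\label{prop:almostall}
For all but finitely many $p$, we have $\Sel(F,W\otimes\Qp/\Zp)=0$.
\end{proposition}
\begin{proof}
Put $d=2m+1$. By potential automorphy \cite[Theorem~5.4.1]{BLGGT}, there is a finite totally real extension $F^+$ of $F$ over which $\Sym^{d-1}H^1(A)$ is cuspidal automorphic. We may first enlarge the base field, so we can assume that $F^+\ne\QQ$ and, for odd $m$, that $\epsilon$ is trivial on $G_{F^+}$. For either parity of $m$, there is then a CM quadratic extension $F'/F^+$ whose character $\eta$ satisfies $\eta^{m+1}=\epsilon|_{G_{F^+}}$.

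The base change to $F'$ is regular algebraic, conjugate self-dual and cuspidal. Since $d$ is odd, a totally definite unitary group in $d$ variables for $F'/F^+$ is quasi-split at all finite places, and the base change descends to an automorphic representation $\pi$ of this group \cite[Th\'eor\`eme~5.4]{Lab}. Choose a finite set $\Sigma$ of places of $F^+$, containing the bad places of $A$ and the places above the rational primes ramified in $F'$, and a neat level $U$, hyperspecial outside $\Sigma$, such that $\pi^U\neq0$. None of these choices depends on $p$.

The invariant bilinear form on $\Sym^{d-1}H^1_{\text{\'et}}(A_{\overline F},\Zp)$ extends the action of $G_{F'}$ to a homomorphism $r$ from $G_{F^+}$ to $\mathcal G_d(\Zp)$, where $\mathcal G_d=(\mathrm{GL}_d\times\mathrm{GL}_1)\rtimes\ZZ/2\ZZ$. For $p>2d$, we have
\begin{equation}\label{eq:ad}
\ad r\cong\bigoplus_{j=0}^{d-1}(\Sym^{2j}T_pA)(-j)\otimes\eta^{j+1}.
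\end{equation}
Indeed, the summands with odd $j$ make up the orthogonal Lie algebra, and their complement is twisted by $\eta$. The summand with $j=m$ is $W|_{G_{F^+}}$.

Let $\mathsf R_p$ be the ring classifying the deformations of $\bar r$, with the similitude character of $r$, that are unramified outside $\Sigma$ and $p$ and are Fontaine--Laffaille above $p$. Let $\mathsf T_p$ be the $\Zp$-algebra generated by the Hecke operators away from $\Sigma$ and $p$ on forms of level $U$ and trivial weight, localized at the maximal ideal of $\bar r$. By \cite[\S4.1]{LTXZZ}, the representation $\bar r$ is rigid for $(\Sigma,\emptyset)$ for almost all $p$. By Serre's open image theorem \cite{Ser}, it is absolutely irreducible on $G_{F'(\mu_p)}$ for almost all $p$. For such $p$, if $p$ is also large and unramified in $F'$, \cite[Theorem~3.6.3]{LTXZZ} gives
\[
\mathsf R_p\cong\mathsf T_p .
\]
The hypothesis of that theorem on cohomology outside the middle degree is empty here, because the group is definite.

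The space of forms of level $U$ is a finite-dimensional semisimple Hecke module that does not depend on $p$. Finitely many Hecke operators separate its systems of eigenvalues, and these systems remain distinct modulo all but finitely many primes. So for almost all $p$ the ring $\mathsf T_p$ is a domain that is finite over $\Zp$. Since $r$ defines a homomorphism $\mathsf R_p\to\Zp$, we obtain $\mathsf R_p=\Zp$.

Now take a class as in $(\ast)$, restrict it to $F^+$, and view it in $H^1(F^+,\ad\bar r)$ by means of \eqref{eq:ad}. The corresponding first order deformation is unramified outside $\Sigma$ and $p$. At a place of $F'$ above $p$, it is the reduction of a lattice in a crystalline representation with the Hodge--Tate weights of $r$, so it is Fontaine--Laffaille. As $\mathsf R_p=\Zp$, this deformation is trivial. Restriction to $F^+$ is injective when $p\nmid[F^+:F]$, and $(\ast)$ follows.
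\end{proof}

\begin{corollary}\label{cor:A}
Theorem~\textup{\ref{thmA}} holds.
\end{corollary}
\begin{proof}
We discard the primes excluded by Proposition~\ref{prop:almostall}, those ramified in $F$, those not exceeding $\max\{2m+1,[F:\QQ]\}$, and those dividing the numerator of $\cH_2(J)$ for some $J\neq\Jord$. By Lemma~\ref{lem:harmonic}(i), this is a finite set.

Let $p$ be any other prime satisfying \textbf{(NS)}. The character $\psi_v$ sends Frobenius to the unit root of $A$ at $v$. This root is congruent to $a_v(A)$ modulo $p$, and it is not $\pm1$ by Hasse's theorem. We have $H^0(F,W)=0$ by Serre's theorem. So Theorem~\ref{thm:congruence} applies with $k=2$, and Lemma~\ref{lem:harmonic}(i) gives the stated formula.
\end{proof}

\subsection{Raising the level}
Let $p$, $\bar\rho$ and $f$ be as in Theorem~\ref{thmB}, and let $N$ be the product of the primes $\ell\ne p$ at which $\bar\rho$ ramifies. In this subsection we put
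\[
\overline W=\Sym^{2m}\bar\rho\otimes\chi^{-mn}\epsilon,
\]
regarded as a representation over $\FF_p$. Its Cartier dual is $\overline W(1)$.

\begin{defn}
A prime $q\nmid pN$ is \emph{auxiliary} if $\epsilon(q)=1$, if $q$ is a primitive root modulo $p$, and if $\bar\rho(\mathrm{Frob}_q)$ has eigenvalues $q^{k/2}$ and $q^{k/2-1}$.
\end{defn}

At an auxiliary prime we have $\overline W|_{G_{\QQ_q}}=\bigoplus_{|j|\le m}\FF_p(j)$. Since $p-1>2m+2$, it follows that
\[
H^1(\QQ_q,\overline W)=H^1(\QQ_q,\FF_p)\oplus H^1(\QQ_q,\FF_p(1)).
\]
Both summands are lines, and the first is the unramified subspace.

For a finite set $\cQ$ of auxiliary primes, let $S_\cQ\subset H^1(\QQ,\overline W)$ be the Selmer group with the following local conditions:
\begin{itemize}
\item the line $H^1(\QQ_q,\FF_p(1))$ at each $q\in\cQ$;
\item the extensions in the Fontaine--Laffaille category at $p$;
\item the unramified classes at all other primes.
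\end{itemize}
Let $S^*_\cQ\subset H^1(\QQ,\overline W(1))$ be the dual Selmer group.

\begin{lemma}\label{lem:kill}
Every finite set of auxiliary primes is contained in a finite set $\cQ$ of auxiliary primes with $S_\cQ=0$.
\end{lemma}
\begin{proof}
Let $\overline M$ be the Fontaine--Laffaille module of $\overline W$. The condition at $p$ is the cokernel of $1-\vp:\Fil^0\overline M\to\overline M$, so it has dimension $\dim H^0(\Qp,\overline W)+m$. At any other prime $\ell$ the condition has dimension $\dim H^0(\QQ_\ell,\overline W)$. We also have $\dim H^0(\mathbb R,\overline W)=m$. The Greenberg--Wiles formula \cite[Proposition~1.6]{Wil} therefore gives $\dim S_\cQ=\dim S^*_\cQ$ for every $\cQ$.

Suppose that $S_\cQ\ne0$, and choose cocycles $\phi$ and $\phi^*$ representing non-zero elements of $S_\cQ$ and $S_\cQ^*$. Let $\Omega$ be the field cut out by $\bar\rho$, $\epsilon$ and $\mu_p$. Since $\SL_2(\FF_p)$ is perfect, it is a normal subgroup of $\Gal(\Omega/\QQ)$, of index prime to $p$. We have $H^1(\SL_2(\FF_p),\Sym^{2m})=0$. Indeed, the $H^1$ of the upper unipotent subgroup is a line on which the diagonal torus acts with weight $-2m-2$, and $0<2m+2<p-1$. So $\phi$ and $\phi^*$ remain non-zero on $G_\Omega$. The modules $\overline W$ and $\overline W(1)$ are irreducible, and they are not isomorphic by Schur's lemma for $\SL_2(\FF_p)$. Hence
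\begin{equation}\label{eq:surj}
(\phi,\phi^*):G_\Omega\longrightarrow\overline W\oplus\overline W(1)
\end{equation}
is surjective.

Let $a$ be a primitive root modulo $p$. As $\epsilon$ is unramified at $p$, there is an element $\gamma\in G_\QQ$ with $\chi(\gamma)\equiv a$, $\epsilon(\gamma)=1$ and $\bar\rho(\gamma)=\operatorname{diag}(a^{k/2},a^{k/2-1})$. It has the eigenvalue $1$ on both $\overline W$ and $\overline W(1)$. By \eqref{eq:surj}, we may multiply $\gamma$ by an element of $G_\Omega$ so that
\[
\phi(\gamma)\notin(\gamma-1)\overline W,\qquad\phi^*(\gamma)\notin(\gamma-1)\overline W(1).
\]
The Chebotarev density theorem now gives an auxiliary prime $q\notin\cQ$ at which $\phi$ and $\phi^*$ are both locally non-zero.

Let $z\in S_{\cQ\cup\{q\}}$. The local pairings of $z$ with $\phi^*$ vanish away from $q$, so by global reciprocity they also vanish at $q$. Since $\res_q\phi^*$ spans the unramified line, $z$ is unramified at $q$. The condition at $q$ then forces $\res_qz=0$. Thus $S_{\cQ\cup\{q\}}$ is a subspace of $S_\cQ$ that does not contain $\phi$. The lemma follows by induction on $\dim S_\cQ$.
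\end{proof}

We use the following theorem of Diamond and Taylor \cite[Theorem~1]{DT}. Suppose that an irreducible $\bar\rho$ arises from a newform of weight $k\le p-2$ and level prime to $p$, and that lifts of $\bar\rho|_{G_{\QQ_\ell}}$ are given for all $\ell\neq p$, almost all of them unramified. Then $\bar\rho$ arises from a newform of weight $k$ and level prime to $p$ whose representation agrees with these lifts on the inertia groups.

Given $\cQ$, we take the lift $\rho_f$ at the primes dividing $N$, a lift with non-trivial unipotent inertia at the primes of $\cQ$, and unramified lifts elsewhere. The result is a newform $g$ of weight $k$, trivial character and level $N\prod_{q\in\cQ}q$. Let $R$ be a stable $\cO$-lattice in $\rho_g$, and define $W$ by \eqref{eq:W}. Its reduction is $\overline W\otimes\FF$.

\begin{lemma}\label{lem:compare}
If $S_\cQ=0$, then $\Sel(\QQ,W\otimes E/\cO)=0$.
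\end{lemma}
\begin{proof}
In view of $(\ast)$, it is enough to show for each prime $\ell$ that the image of $H^1_f(\QQ_\ell,W)$ satisfies the local condition defining $S_\cQ\otimes\FF$. For $\ell=p$ this follows from the exactness of the Fontaine--Laffaille functor.

Let $\ell\notin\cQ\cup\{p\}$, with inertia group $I_\ell$. We claim that $H^1(I_\ell,W)$ is torsion-free. If $\epsilon$ ramifies at $\ell$, this group is zero. If neither $\epsilon$ nor $\bar\rho$ ramifies, then $I_\ell$ acts trivially and the claim is clear. In the remaining case $I_\ell$ acts through a procyclic pro-$p$ group. A generator $\gamma$ is unipotent and has a single Jordan block modulo $\varpi$, because $p>2m$. So $H^1(I_\ell,W)\cong W/(\gamma-1)W$ is free of rank one. The claim implies that every class in $H^1_f(\QQ_\ell,W)$ is unramified.

Finally, let $q\in\cQ$. The representation $\rho_g|_{G_{\QQ_q}}$ is an unramified twist of a ramified extension of $1$ by $\chi$. Hence $W$ has a filtration with graded pieces $\cO(j)$ for $|j|\le m$, and $W^{I_q}=\cO(m)$. Neither $W$ nor $W(1)$ has non-zero $G_{\QQ_q}$-invariants, so $H^1(\QQ_q,W)$ is torsion by local duality and the Euler characteristic formula. Let $W^+\subset W$ be the step of the filtration with graded pieces $\cO(j)$ for $j\ge1$. The modules $\cO(j)$ with $-m\le j<0$ have no cohomology, and so
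\[
H^1(\QQ_q,W/W^+)\cong H^1(\QQ_q,\cO)
\]
is torsion-free. It follows that every class in $H^1(\QQ_q,W)$ comes from $W^+$. Its reduction therefore lies in $H^1(\QQ_q,\FF(1))$.
\end{proof}

\begin{corollary}\label{cor:B}
Theorem~\textup{\ref{thmB}} holds.
\end{corollary}
\begin{proof}
There are infinitely many auxiliary primes, by the Chebotarev density theorem applied to the element $\gamma$ in the proof of Lemma~\ref{lem:kill}. That lemma therefore gives infinitely many sets $\cQ$ with $S_\cQ=0$, and the corresponding newforms $g$ have distinct levels.

Since $k<p$, the representation $\bar\rho|_{G_{\Qp}}$ determines $a_p(g)$ modulo $\varpi$. So $g$ is ordinary with $a_p(g)\equiv a_p(f)$, and $R|_{G_{\Qp}}$ is non-split modulo $\varpi$. The unit root of $g$ is not $\pm1$, because its complex absolute value is $p^{(k-1)/2}$. We have $H^0(\QQ,W)=0$, as $\overline W$ is absolutely irreducible of dimension greater than one. Lemma~\ref{lem:compare} shows that Theorem~\ref{thm:congruence} applies to $g$.
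\end{proof}

\begin{corollary}\label{cor:existence}
Corollary~\textup{\ref{cor:intro}} holds for every prime $p\ge\max\{11,2m+5\}$ that divides the numerator of none of the numbers $\cH_2(J)$ with $J\ne\Jord$.
\end{corollary}
\begin{proof}
By Deuring's theorem there is an elliptic curve over $\FF_p$ with trace of Frobenius $2$. Choose a lift to $\ZZ/p^2\ZZ$ that is not the canonical one, and write it in the form
\[
Y^2+XY=X^3+a_4X+a_6 .
\]
Its invariants are $c_4=1-48a_4$ and $c_6=-1+72a_4-864a_6$. Lift $a_4$ to $\ZZ$, and note that $c_4$ is prime to $6$. By the Chinese remainder theorem we can lift $a_6$ so that no prime factor $\ell\ne p$ of $c_4$ divides $c_6$. The resulting curve $A/\QQ$ is semistable.

The representation $\bar\rho=A[p]$ is modular of weight two and square-free level \cite{Wil}, and it is surjective by \cite[Theorem~4]{Maz}. It is non-split at $p$ by Serre--Tate theory (see \cite[\S17]{Gro}), and $a_p(A)^2=4\not\equiv1\pmod p$. Theorem~\ref{thmB} and Lemma~\ref{lem:harmonic}(i) now give infinitely many $g$ for which $\cL(V_g,D_J)$ is a unit for every $J\ne\Jord$. These forms have no complex multiplication, since $\bar\rho$ is surjective. Finally, the eigenvalues in \eqref{eq:phiv} are distinct, so every refinement of $V_g$ with an exceptional zero is one of the $D_J$.
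\end{proof}

\end{document}
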